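\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}

\DeclareMathOperator{\id}{Id}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\codim}{codim}
\newcommand{\R}{\mathbb{R}}
\theoremstyle{plain}
\newtheorem{twr}{Theorem}[section]
\newtheorem{lem}[twr]{Lemma}
\newtheorem{cor}[twr]{Corollary}
\newtheorem{problem}[twr]{Problem}
\numberwithin{equation}{section}

\begin{document}
\pagestyle{plain}
\title{Dimension-free estimates of the relative projection constant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct $n$-dimensional real normed spaces in which every projection onto a hyperplane has norm at least $2-C(\log n/n)^{1/7}$. The constant $2$ is best possible. More generally, these spaces can be chosen to satisfy the Daugavet equation up to a small error for all operators of rank at most a small multiple of $n$. By a second construction we show that there is an absolute constant $c>0$ such that, for every $n\geq 3$, some $n$-dimensional space $X$ satisfies $\lambda(Y,X)>1+c$ for all subspaces $Y$ with $2\leq\dim Y\leq n-1$. This settles a problem of Bosznay and Garay from 1986 up to the value of $c$. The spaces in the second construction are almost Euclidean, so they also give a negative answer to a question of Milman.
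\end{abstract}

\maketitle

\section{Introduction}

All normed spaces in this paper are real and finite-dimensional. A \emph{projection} from $X$ onto its subspace $Y$ is a linear map $P:X\to Y$ which fixes every vector of $Y$. The least possible norm of such a map is the \emph{relative projection constant} $\lambda(Y,X)$.

By the Hahn--Banach theorem, $\lambda(Y,X)=1$ when $\dim Y=1$. For subspaces of higher dimension this equality is exceptional. Bohnenblust \cite{boh41} found subspaces of $\ell_p^N$ in which it fails for every $Y$ with $2\leq\dim Y<\dim X$. Bosznay and Garay \cite{bg} showed that a generic space has the same property, and asked for estimates of
$$\Lambda(n)=\sup_{\dim X=n}\ \min\{\lambda(Y,X):\ 2\leq\dim Y\leq n-1\},\qquad n\geq3.$$
The version of their problem for hyperplanes concerns
$$\Lambda_H(n)=\sup_{\dim X=n}\ \min\{\lambda(Y,X):\ \dim Y=n-1\}.$$
It is known that $\Lambda(n)\leq\frac43$ (see \cite{cl}) and $\Lambda_H(n)\leq2-\frac2n$ (see \cite{boh38}).

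Kobos \cite{kob15} proved that $\Lambda_H(n)>1+\exp(-Cn^2\log n)$ for $n\geq4$, using subspaces of $\ell_{2p}^N$, and later obtained bounds for spherical polytopes \cite{kob20}. Epperlein \cite{epp} showed that $\Lambda(3)\geq1.01$. The strongest result in high dimensions is the recent theorem of Kobos \cite{kob26}, which builds on the work of Gleit and Lazar \cite{gl} on spaces of matrices. It states that for every $k$ there is $c_k>1$ such that, in each dimension $n\geq k+2$, some space has $\lambda(Y,X)\geq c_k$ whenever $1\leq\codim Y\leq k$. The constants $c_k$ come from a compactness argument and are not explicit. The spaces are $\ell_\infty$-sums, so they give no information about $\Lambda(n)$.

Our first goal is to reach the optimal constant for hyperplanes. It follows from an estimate for all operators of small rank. Logarithms are natural throughout.

\begin{twr}
\label{main1}
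Let $n\geq3$ and $k\geq1$ be integers and put
$$\varepsilon=80\left(\frac{k+\log n}{n}\right)^{1/7}.$$
There exists an $n$-dimensional normed space $X$ such that
$$\|\id+T\|\geq(1-\varepsilon)(1+\|T\|)$$
for every linear operator $T:X\to X$ of rank at most $k$. In particular, $\lambda(Y,X)\geq2-2\varepsilon$ for every subspace $Y$ with $1\leq\codim Y\leq k$.
\end{twr}

Taking $k=1$, or $k$ proportional to $n$, and recalling the upper bound above, we get the following.

\begin{cor}
\label{cor1}
For every $n\geq3$ we have
$$2-160\left(\frac{1+\log n}{n}\right)^{1/7}\leq\Lambda_H(n)\leq2-\frac2n,$$
and so $\Lambda_H(n)\to2$. Moreover, if $0<\varepsilon<1$ and $n$ is large enough, then there is an $n$-dimensional space $X$ with $\lambda(Y,X)\geq2-\varepsilon$ for all proper subspaces $Y$ of codimension at most $\frac12(\varepsilon/160)^7n$.
\end{cor}

Up to an arbitrarily small loss, the same bounds hold in the class of spaces studied in \cite{kob15}. Indeed, our unit ball is a polytope, so the norm has the form $\max_{i\leq N}|f_i(x)|$, and this differs from $(\sum_i|f_i(x)|^{2p})^{1/2p}$ by a factor of at most $N^{1/2p}$.

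Our second goal is the original problem, in which all non-trivial subspaces are considered at once. We write $d_{BM}$ for the Banach--Mazur distance.

\begin{twr}
\label{main2}
Let $n\geq3$ and $0<\delta\leq10^{-19}$. There exists an $n$-dimensional normed space $X$ with $d_{BM}(X,\ell_2^n)\leq1+\delta$ such that
$$\lambda(Y,X)>1+10^{-41}\delta^2$$
for every subspace $Y$ with $2\leq\dim Y\leq n-1$.
\end{twr}

\begin{cor}
\label{cor2}
For every $n\geq3$ we have $1+10^{-79}<\Lambda(n)\leq\frac43$.
\end{cor}

This solves \cite[Problem 6.3]{kob15} as far as the existence of a bound for all subspaces is concerned, and it answers \cite[Question 3.1]{kob26} affirmatively. According to \cite{kob26}, no bound independent of $n$ was known even for two-dimensional subspaces.

Theorem \ref{main2} also settles a question of Milman, recorded in \cite{gw}. Given $k$, $C$ and $\varepsilon$, must every space of sufficiently large dimension within distance $C$ of a Euclidean space contain a $k$-dimensional subspace which is $(1+\varepsilon)$-Euclidean and $(1+\varepsilon)$-complemented? Gowers and Wyczesany \cite{gw} disproved a stronger form of this statement, in which the Euclidean structure is fixed and the projection has to be orthogonal. By Theorem \ref{main2}, the answer to the question itself is negative for all $k\geq2$ and $C>1$, once $\varepsilon$ is small enough in terms of $C$.

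The paper is organized as follows. Section \ref{secsigns} contains a probabilistic lemma on sign vectors, which is used in Section \ref{secmain1} to prove Theorem \ref{main1}. In Section \ref{secproj} we find a necessary condition for a subspace to admit a projection of small norm, when the norm is given by a form of degree $8$. In Section \ref{secform} we show that for a random form no non-trivial subspace satisfies this condition. Theorem \ref{main2} is deduced in Section \ref{secmain2}, and Section \ref{secend} lists what remains open.

Let us indicate the earlier ideas on which we draw. The identity $\|\id+T\|=1+\|T\|$ is the Daugavet equation. Its validity for all rank-one operators is equivalent to a condition on slices of the unit ball \cite{kssw}, and we verify an approximate form of that condition; see \cite{kl} for projection constants in such spaces. In infinite dimensions the condition can be forced by repeatedly splitting vectors in new directions, as in \cite{kw}. The difficulty in Theorem \ref{main1} is to make such a process close up in a fixed dimension. In the proof of Theorem \ref{main2} we use the fact that a projection of small norm almost preserves supporting functionals, as do \cite{kob15} and \cite{gw}. We combine it with the scheme of small ball estimates and nets introduced by Gluskin \cite{glu} and Szarek \cite{sza}. Those two papers give bounds of order $\sqrt n$ when both the dimension and the codimension of $Y$ are proportional to $n$, which is much more than Theorem \ref{main2} gives in that range.

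\section{Lemma about sign vectors}
\label{secsigns}

In this section and the next, $n$, $k$ and $m$ are positive integers such that
\begin{equation}
\label{standing}
m\geq46\quad\text{and}\quad n\geq40m^7L,\qquad\text{where }L=k+\log n.
\end{equation}
We identify functionals on $\R^n$ with vectors by means of the standard inner product. Put
$$d=\lfloor n/m\rfloor,\qquad D=5^kn^2,$$
and fix a prime $p$ with $3mD^m\leq p\leq6mD^m$. Note that $d\geq n/(2m)\geq20m^6L$ and $\log D\leq2L$. Fix also pairwise disjoint sets $I_1,\ldots,I_m\subset\{1,\ldots,n\}$, each with $d$ elements.

A \emph{word} is a sequence of at most $m$ letters from $\{1,\ldots,D\}$; the empty word $\emptyset$ is allowed. We write $|u|$ for the length of $u$ and $ua$ for the word $u$ followed by the letter $a$. The notation $u\preceq v$ means that $u$ is an initial part of $v$, and $u\prec v$ means that in addition $u\neq v$.

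A \emph{tree} is a pair $\tau=(i,t)\in\{1,\ldots,m\}\times\mathbb{F}_p$, and $i$ is its \emph{type}. A \emph{node} of the tree $\tau$ is a pair $(\tau,u)$, where $u$ is a non-empty word. Let $\mathcal N$ be the set of all nodes of all trees. Then $|\mathcal N|\leq2mpD^m$ and $p\leq D^{m+1}$, so that
\begin{equation}
\label{count}
n+|\mathcal N|\leq p^2\leq e^{4(m+1)L}\leq e^{5mL}.
\end{equation}
A \emph{segment} is a set of nodes of the form $\{(\tau,v'):u\prec v'\preceq v\}$, where $u\prec v$. A segment has at most $m$ elements, and there are at most $m|\mathcal N|$ segments.

To each node $\nu$ of a tree of type $i$ we shall assign a vector $\sigma_\nu\in\R^n$, whose coordinates are $\pm1$ on $I_i$ and $0$ elsewhere. We then put
$$z_\nu=\frac md\,\sigma_\nu,\qquad z_\nu^*=\frac1m\,\sigma_\nu,$$
and regard $z_\nu^*$ as a functional. Clearly $z_\nu^*(z_\nu)=1$.

\begin{lem}
\label{signs}
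The vectors $\sigma_\nu$ can be chosen so that the following hold.
\begin{enumerate}
\item[(i)] $|z_\nu^*(z_\mu)|\leq m^{-2}$ whenever $\nu\neq\mu$.
\item[(ii)] For every $h\in[-1,1]^n$ there is a set $M(h)$ of at most $n$ nodes such that $|h(\sum_{\nu\in\Sigma}z_\nu)|\leq1/m$ for every segment $\Sigma$ disjoint from $M(h)$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose all the signs independently and uniformly. By Hoeffding's inequality, a sum of at most $N$ independent symmetric signs exceeds $t>0$ with probability at most $\exp(-t^2/(2N))$.

The number $z_\nu^*(z_\mu)=\langle\sigma_\nu,\sigma_\mu\rangle/d$ is zero if the two trees have different types. Otherwise it is an average of $d$ independent signs. By \eqref{count}, condition (i) therefore fails with probability at most
$$|\mathcal N|^2\exp\left(-\frac d{2m^4}\right)\leq\exp(10mL-10m^2L)<\frac12.$$

Next, fix pairwise disjoint segments $\Sigma_1,\ldots,\Sigma_d$, signs $\theta_1,\ldots,\theta_d$ and a vector $\chi\in\{-1,1\}^n$. The left-hand side of the inequality
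\begin{equation}
\label{bad}
\sum_{j=1}^d\theta_j\sum_{\nu\in\Sigma_j}\langle\chi,\sigma_\nu\rangle>\frac{d^2}{m^2}
\end{equation}
is a sum of at most $md^2$ independent signs. Hence \eqref{bad} has probability at most $\exp(-d^2/(2m^5))\leq e^{-10mLd}$. The number of choices of the segments, the signs and $\chi$ is at most
$$(2m|\mathcal N|)^d\,2^n\leq e^{6mLd}e^{2md}\leq e^{8mLd}.$$
So the probability that \eqref{bad} holds for some choice is less than $\frac12$. We fix vectors $\sigma_\nu$ for which (i) holds and \eqref{bad} never does.

Let $h\in[-1,1]^n$. Among the segments with $|h(\sum_{\nu\in\Sigma}z_\nu)|>1/m$, take a maximal pairwise disjoint family. If it had $d$ or more members, then \eqref{bad} would hold with $h$ in place of $\chi$ and with suitable signs. It would then also hold for some vertex $\chi$ of the cube, which is impossible. Thus the union $M(h)$ of the family has at most $md\leq n$ nodes. By maximality it has the required property.
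\end{proof}

\section{Proof of Theorem \ref{main1}}
\label{secmain1}

There is nothing to prove if $\varepsilon\geq1$. Otherwise put $m=\lfloor(n/(40L))^{1/7}\rfloor$. Since $40^{1/7}<1.7$, we have $m>47/\varepsilon-1>46/\varepsilon$. Hence \eqref{standing} holds and $45/m<\varepsilon$. We fix vectors as in Lemma \ref{signs}.

\subsection*{The space}
Let $e_1,\ldots,e_n$ be the canonical basis of $\R^n$. An \emph{anchor} is either an index $j\in\{1,\ldots,n\}$ or a node. With each anchor we associate a vector:
$$x_j=e_j,\qquad x_{(\tau,v)}=\sum_{\emptyset\prec v'\preceq v}z_{(\tau,v')}.$$
We also put $x_{(\tau,\emptyset)}=0$.

A \emph{line} is a set of trees of the form $\{(i,ri+s):1\leq i\leq m\}$, where $r,s\in\mathbb F_p$. There are $p^2$ lines. Each contains exactly one tree of every type, and two distinct lines have at most one tree in common, because $p>m$. By \eqref{count} we can assign a line $S(b)$ to every anchor $b$ so that distinct anchors receive distinct lines.

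For an anchor $b$ and a word $v$ define
$$\alpha_v=1-\frac{|v|}m,\qquad\bar x(b,v)=\frac1m\sum_{\tau\in S(b)}x_{(\tau,v)},\qquad y(b,v)=\alpha_vx_b+(1+\alpha_v)\,\bar x(b,v).$$
Let $B$ be the convex hull of all the vectors $\pm y(b,v)$. Since $y(b,\emptyset)=x_b$, the set $B$ contains every $x_b$, and hence every $\bar x(b,v)$. In particular it contains $\pm e_1,\ldots,\pm e_n$. So $B$ is the unit ball of a normed space $X=(\R^n,\|\cdot\|)$, and every functional of norm at most $1$ on $X$ belongs to $[-1,1]^n$.

If $|v|=m$, then $y(b,v)=\bar x(b,v)$ is an average of vectors of the form $y(b',\emptyset)$. Therefore
\begin{equation}
\label{closing}
B=\conv\{\pm y(b,u):\ b\text{ is an anchor},\ |u|<m\}.
\end{equation}
This is the point at which the construction closes up: each generator $y(b,u)$ in \eqref{closing} has $D$ successors $y(b,ua)$ in $B$. We shall show that a given functional can be modified so as to almost norm a typical successor, while its norm and its values on a given $k$-dimensional subspace hardly change.

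\subsection*{The choice of a successor}
Let $T\neq0$ have rank at most $k$ and put $Z=T(X)$. By \eqref{closing} there are an anchor $b$, a word $u$ with $|u|<m$, and a functional $h$ of norm $1$ such that $h(Ty(b,u))=\|T\|$. The functional $f=(h\circ T)/\|T\|$ satisfies $\|f\|\leq1$ and $f(y(b,u))=1$.

Let $W$ be a $\frac12$-net in $B\cap Z$, with respect to the norm of $X$, such that $|W|\leq5^k$. For each $w\in W$ fix a representation
$$w=\sum_{(b',v)}\lambda_w(b',v)\,y(b',v),\qquad\sum_{(b',v)}|\lambda_w(b',v)|\leq1.$$

Call an anchor $b'$ \emph{noisy} if at least two trees of $S(b')$ have a node in $M(h)$. At most $n$ trees have such a node, and two trees lie on at most one line. So there are at most $\binom n2$ noisy anchors. For a letter $a$ put
\begin{align*}
\Gamma_a&=\{(\tau,v):\ \tau\in S(b),\ ua\preceq v\}\subset\mathcal N,\\
V_a&=\{(b',v):\ b'\in\Gamma_a,\ v\text{ is a word}\}\cup\{(b,v):\ ua\preceq v\}.
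\end{align*}
We claim that $a$ can be chosen so that
\begin{enumerate}
\item[(a)] $\Gamma_a$ contains no element of $M(h)\cup M(f)\cup\{b\}$ and no noisy anchor;
\item[(b)] $\sum_{(b',v)\in V_a}|\lambda_w(b',v)|\leq1/m$ for every $w\in W$.
\end{enumerate}
The sets $\Gamma_a$ are pairwise disjoint, so (a) excludes at most $2n+1+\binom n2\leq n^2$ letters. Each pair $(b',v)$ lies in at most two of the sets $V_a$, so (b) excludes at most $2m5^k\leq n5^k$ letters. As $n^2+n5^k<D$, the claim follows.

Fix such a letter $a$ and write $\Gamma=\Gamma_a$, $V=V_a$, $\alpha=\alpha_{ua}$ and $y=y(b,ua)$. We have
$$y(b,u)-y=\frac1m\bigl(x_b+\bar x(b,u)\bigr)-\frac{1+\alpha}m\sum_{\tau\in S(b)}z_{(\tau,ua)}.$$
By (a) and Lemma \ref{signs}(ii), $|f(z_{(\tau,ua)})|\leq1/m$ for all $\tau\in S(b)$. Hence
\begin{equation}
\label{fy}
f(y)\geq1-\frac4m.
\end{equation}

\subsection*{The modified functional}
Define
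$$c=\frac{1-\alpha h(x_b)}{1+\alpha}\in[0,1],\qquad c_\tau=c-h(x_{(\tau,u)})\quad(\tau\in S(b)),$$
and
$$\psi=\sum_{\tau\in S(b)}c_\tau z^*_{(\tau,ua)},\qquad g=h+\psi.$$
Note that $|c_\tau|\leq2$. We first show that for every anchor $b'$
\begin{equation}
\label{psi}
\begin{aligned}
|\psi(x_{b'})-c_\tau|&\leq2/m&&\text{if }b'=(\tau,v)\in\Gamma,\\
|\psi(x_{b'})|&\leq2/m&&\text{if }b'\notin\Gamma.
\end{aligned}
\end{equation}
The $m$ summands of $\psi$ are supported on the disjoint sets $I_1,\ldots,I_m$. So each coordinate of $\psi$ has absolute value at most $2/m$, which covers the anchors $b'\in\{1,\ldots,n\}$. Now let $b'=(\tau',v)$ be a node, and let $\tau$ be the tree of $S(b)$ of the same type as $\tau'$. Then
$$\psi(x_{b'})=c_\tau\sum_{\emptyset\prec v'\preceq v}z^*_{(\tau,ua)}(z_{(\tau',v')}).$$
The node $(\tau,ua)$ is one of the nodes $(\tau',v')$ in this sum exactly when $b'\in\Gamma$, and it then contributes $1$. There are at most $m$ other terms, each of absolute value at most $m^{-2}$ by Lemma \ref{signs}(i). This proves \eqref{psi}.

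If $(\tau,v)\in\Gamma$, then $x_{(\tau,v)}-x_{(\tau,u)}$ is the sum of the vectors $z_\nu$ over a segment contained in $\Gamma$. By (a) this segment misses $M(h)$, so $|h(x_{(\tau,v)})-h(x_{(\tau,u)})|\leq1/m$. Together with \eqref{psi} this gives
\begin{equation}
\label{reset}
|g(x_{b'})-c|\leq\frac3m\qquad\text{for all }b'\in\Gamma.
\end{equation}

Suppose next that $b'\neq b$, or that $b'=b$ and $ua\not\preceq v$. Then at most one of the pairs $(\tau,v)$ with $\tau\in S(b')$ belongs to $\Gamma$, since distinct lines share at most one tree. By \eqref{psi}, in this situation
\begin{equation}
\label{other}
|\psi(\bar x(b',v))|\leq\frac2m+\frac2m=\frac4m.
\end{equation}

We can now estimate $g$ on all the vectors $y(b',v)$. There are three cases.

\smallskip
\emph{Case 1: $(b',v)\notin V$.} Then $b'\notin\Gamma$ and \eqref{other} applies. Thus
\begin{equation}
\label{outside}
|\psi(y(b',v))|\leq\frac2m+2\cdot\frac4m=\frac{10}m,
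\end{equation}
and so $|g(y(b',v))|\leq1+10/m$.

\smallskip
\emph{Case 2: $b'=b$ and $ua\preceq v$.} Since $b\notin\Gamma$, we have $|g(x_b)-h(x_b)|\leq2/m$. By \eqref{reset} we have $|g(\bar x(b,v))-c|\leq3/m$. Hence
$$|g(y(b,v))-\varphi(\alpha_v)|\leq\frac8m,\qquad\text{where }\varphi(t)=t\,h(x_b)+(1+t)c.$$
The function $\varphi$ is affine, $\varphi(0)=c\in[0,1]$, $\varphi(\alpha)=1$, and $0\leq\alpha_v\leq\alpha$. Therefore $|g(y(b,v))|\leq1+8/m$. Taking $v=ua$ we also get
\begin{equation}
\label{gy}
g(y)\geq1-\frac8m.
\end{equation}

\smallskip
\emph{Case 3: $b'\in\Gamma$.} By (a), $b'\neq b$ and $b'$ is not noisy. So for all $\tau\in S(b')$, with at most one exception, Lemma \ref{signs}(ii) gives $|h(x_{(\tau,v)})|\leq1/m$. For the exceptional tree we use $|h(x_{(\tau,v)})|\leq1$. It follows that $|h(\bar x(b',v))|\leq2/m$, and then $|g(\bar x(b',v))|\leq6/m$ by \eqref{other}. Using \eqref{reset} we conclude that
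$$|g(y(b',v))|\leq1+\frac3m+2\cdot\frac6m=1+\frac{15}m.$$

\subsection*{Conclusion}
The three cases show that $\|g\|\leq1+15/m$, and in particular $\|\psi\|\leq3$. By \eqref{outside} and (b),
$$|\psi(w)|\leq\frac{10}m+\frac3m=\frac{13}m\qquad\text{for all }w\in W.$$
Since $W$ is a $\frac12$-net, the restriction of $\psi$ to $Z$ has norm at most $26/m$. Combining this with \eqref{fy} and \eqref{gy}, we obtain
\begin{align*}
\left(1+\frac{15}m\right)\|\id+T\|&\geq g(y+Ty)=g(y)+\|T\|f(y)+\psi(Ty)\\
&\geq1-\frac8m+\|T\|\left(1-\frac4m-\frac{26}m\right)\geq\left(1-\frac{30}m\right)(1+\|T\|).
\end{align*}
Hence $\|\id+T\|\geq(1-45/m)(1+\|T\|)\geq(1-\varepsilon)(1+\|T\|)$.

Finally, let $P$ be a projection onto a subspace $Y$ with $1\leq\codim Y\leq k$. Then $T=P-\id$ has rank at most $k$, and $\|T\|\geq1$ because $-T$ is a non-zero projection. Thus $\|P\|\geq2-2\varepsilon$. \qed

\section{Projections of small norm and forms of degree eight}
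\label{secproj}

From now on $|\cdot|$ denotes the Euclidean norm of $\R^n$, and \emph{unit vector} means a vector with $|x|=1$. The notation of the two previous sections is no longer in force. The norm $\|A\|$ of a multilinear form is the supremum of $|A|$ over tuples of unit vectors. An argument repeated $j$ times is written as $x^j$. We shall use Banach's theorem \cite{ban}: a symmetric $j$-linear form $F$ on a Euclidean space satisfies $\|F\|=\sup_{|x|=1}|F(x^j)|$.

Let $E$ be the symmetrization of the $8$-linear form $\langle x_1,x_2\rangle\langle x_3,x_4\rangle\langle x_5,x_6\rangle\langle x_7,x_8\rangle$. It has norm $1$, it is invariant under orthogonal maps, and it vanishes when one of its arguments is orthogonal to all the others. Expanding $E((x+tw)^8)=|x+tw|^8$ in powers of $t$ gives
\begin{equation}
\label{E}
E(x^7,w)=|x|^6\langle x,w\rangle,\qquad E(x^6,w^2)\geq\tfrac17|x|^6|w|^2.
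\end{equation}

For a symmetric $8$-linear form $A$ and a non-zero proper subspace $Y\subset\R^n$ define
$$\Phi_A(Y)=\inf_R\ \sup\ |A(y_1,\ldots,y_7,w)-E(y_1,\ldots,y_7,Rw)|.$$
The infimum is taken over all linear maps $R:Y^\perp\to Y$, and the supremum over all unit vectors $y_1,\ldots,y_7\in Y$ and $w\in Y^\perp$.

\begin{lem}
\label{projection}
Let $A$ be a symmetric $8$-linear form on $\R^n$ with $\|A\|\leq1$, and let $0<\delta\leq\frac17$. Then
$$\|x\|=\bigl(|x|^8+\delta A(x^8)\bigr)^{1/8}$$
is a norm, and the space $X=(\R^n,\|\cdot\|)$ satisfies $d_{BM}(X,\ell_2^n)\leq1+\delta$. If $0<64\sqrt\eta\leq\delta$ and $Y$ is a non-zero proper subspace with $\lambda(Y,X)\leq1+\eta$, then
$$\Phi_A(Y)\leq\frac{128\sqrt\eta}\delta+3\delta.$$
\end{lem}

\begin{proof}
Put $F=E+\delta A$ and $N(x)=F(x^8)$. By \eqref{E}, the second derivative of $N$ at $x$ in the direction $w$ is
$$56F(x^6,w^2)\geq56\left(\tfrac17-\delta\right)|x|^6|w|^2\geq0.$$
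Thus $N$ is convex, even and homogeneous of degree $8$, and $(1-\delta)|x|^8\leq N(x)\leq(1+\delta)|x|^8$. It follows that $N^{1/8}$ is a norm and that
$$d_{BM}(X,\ell_2^n)\leq\left(\frac{1+\delta}{1-\delta}\right)^{1/8}\leq1+\delta.$$

Let $P$ be a projection onto $Y$ of norm at most $1+\eta$ in $X$. Take unit vectors $y\in Y$ and $z\in\ker P$, and let $|t|\leq1$. Since $P(y+tz)=y$ and $N(y)\leq2$,
$$N(y+tz)\geq(1+\eta)^{-8}N(y)\geq N(y)-16\eta.$$
On the other hand, the binomial formula and the bound $\|F\|\leq2$ give
$$N(y+tz)\leq N(y)+8tF(y^7,z)+494t^2.$$
Choosing $t=\pm\sqrt\eta$ we get $|F(y^7,z)|\leq64\sqrt\eta$. By Banach's theorem, applied on $Y$,
\begin{equation}
\label{kernel}
|F(y_1,\ldots,y_7,z)|\leq64\sqrt\eta\,|z|
\end{equation}
for all unit vectors $y_1,\ldots,y_7\in Y$ and all $z\in\ker P$.

Now let $w\in Y^\perp$ be a unit vector and put $z=w-Pw\in\ker P$. For unit vectors $y_1,\ldots,y_7\in Y$, abbreviated to $\mathbf y$, we have $E(\mathbf y,w)=0$. Hence
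\begin{equation}
\label{identity}
F(\mathbf y,z)=-E(\mathbf y,Pw)+\delta A(\mathbf y,z).
\end{equation}
If $Pw\neq0$, we apply this with every $y_i$ equal to $Pw/|Pw|$. By \eqref{E} and \eqref{kernel},
$$|Pw|\leq(64\sqrt\eta+\delta)|z|\leq2\delta(1+|Pw|).$$
So in any case $|Pw|\leq3\delta$ and $|z|\leq2$. Let $R$ be the restriction of $\delta^{-1}P$ to $Y^\perp$. Then \eqref{identity} can be rewritten as
$$A(\mathbf y,w)-E(\mathbf y,Rw)=\delta^{-1}F(\mathbf y,z)+A(\mathbf y,Pw).$$
The right-hand side has absolute value at most $128\sqrt\eta/\delta+3\delta$, as required.
\end{proof}

\section{Estimating a random form on all subspaces}
\label{secform}

Let $n\geq3$. Let $G_0$ be the $8$-linear form on $\R^n$ whose $n^8$ coefficients are independent standard Gaussian variables. Let $G$ be its symmetrization, and put
$$A=\frac G{16\sqrt n}.$$
We first fix the subspace. A subspace of dimension $k$ depends on $q=k(n-k)$ parameters. The lemma below exhibits $4q$ independent coefficients of $A$, and the freedom in the choice of $R$ accounts for only $q$ of them.

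\begin{lem}
\label{smallball}
Let $Y\subset\R^n$ be a fixed subspace of dimension $k$, where $2\leq k\leq n-1$, and let $q=k(n-k)$. Then for every $t>0$
$$\mathbb P\bigl(\Phi_A(Y)<t\bigr)\leq(10^4t)^{3q}.$$
\end{lem}

\begin{proof}
Choose an orthonormal basis $e_1,\ldots,e_n$ of $\R^n$ whose first $k$ vectors span $Y$. The coefficients of $G_0$ in this basis are again independent standard Gaussian variables. The number $G(e_{i_1},\ldots,e_{i_8})$ is the average of these coefficients over the distinct rearrangements of $(i_1,\ldots,i_8)$. So it is a centered Gaussian variable of variance at least $1/8!>201^{-2}$, and distinct multisets of indices give independent variables.

Consider the vector $\xi\in\R^{4q}$ with coordinates
$$\xi_{r,i,j}=G(e_1^{2r},e_2^{6-2r},e_i,e_j),\qquad0\leq r\leq3,\quad1\leq i\leq k<j\leq n.$$
The multiset of indices determines $(r,i,j)$. Indeed, $j$ is the only index greater than $k$, and $i$ is the only other index of odd multiplicity. Hence the coordinates of $\xi$ are independent. As $R$ runs over the linear maps $Y^\perp\to Y$, the vectors
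$$\bigl(E(e_1^{2r},e_2^{6-2r},e_i,Re_j)\bigr)_{r,i,j}$$
form a fixed linear subspace $\mathcal L\subset\R^{4q}$ of dimension at most $q$.

Put $\kappa=\min\{k,n-k\}$, so that $n\kappa\leq2q$. Suppose that $\Phi_A(Y)<t$. Then for a suitable $R$ each of the four $k\times(n-k)$ matrices
$$\bigl(A(e_1^{2r},e_2^{6-2r},e_i,e_j)-E(e_1^{2r},e_2^{6-2r},e_i,Re_j)\bigr)_{i,j}$$
has operator norm at most $t$, and so Hilbert--Schmidt norm at most $t\sqrt\kappa$. Therefore
$$\dist(\xi,\mathcal L)\leq16\sqrt n\cdot2t\sqrt\kappa\leq32t\sqrt{2q}=:\rho.$$

Fix a subspace of $\mathcal L^\perp$ of dimension $3q$. The orthogonal projection of $\xi$ onto it is a Gaussian vector with covariance at least $201^{-2}\id$, so its density is at most $(201^2/(2\pi))^{3q/2}$. A ball of radius $\rho$ in $\R^{3q}$ has volume at most $(2\pi e\rho^2/(3q))^{3q/2}$. Consequently
$$\mathbb P\bigl(\dist(\xi,\mathcal L)\leq\rho\bigr)\leq\left(\frac{201^2\cdot2048\,e\,t^2}3\right)^{3q/2}\leq(10^4t)^{3q}.\qedhere$$
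\end{proof}

We pass to all subspaces by means of nets. We use the standard volume bound: a subset of the unit ball of an $N$-dimensional normed space contains a $\theta$-net with at most $(1+2/\theta)^N$ elements.

\begin{lem}
\label{form}
With positive probability, $\|A\|\leq1$ and $\Phi_A(Y)>10^{-18}$ for every subspace $Y$ with $2\leq\dim Y\leq n-1$.
\end{lem}

\begin{proof}
Take a $\frac1{16}$-net of the Euclidean sphere with at most $33^n$ elements. Replacing the arguments one at a time, we see that $\|G_0\|$ is at most twice the maximum of $|G_0|$ over $8$-tuples from the net. Each of these values of $G_0$ is a standard Gaussian variable. Since $\|G\|\leq\|G_0\|$,
$$\mathbb P(\|A\|>1)\leq33^{8n}\cdot2e^{-32n}\leq2e^{-4n}<\tfrac12.$$

Put $\gamma=10^{-18}$ and $\theta=\gamma/16$. Fix $k$ with $2\leq k\leq n-1$, and let $q$ and $\kappa$ be as above. We give the set of $k$-dimensional subspaces the metric $\|Q_Y-Q_{Y'}\|$, where $Q_Y$ is the orthogonal projection onto $Y$ and the norm is the Euclidean operator norm. One of $Q_Y$ and $\id-Q_Y$ has the form $JJ^*$ for an isometric embedding $J:\R^\kappa\to\R^n$, and $\|JJ^*-J'J'^*\|\leq2\|J-J'\|$. So a $\frac\theta2$-net in the set of these embeddings yields a $\theta$-net $\mathcal G_k$ of subspaces with
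$$|\mathcal G_k|\leq(1+4/\theta)^{n\kappa}\leq(65/\gamma)^{2q}.$$

Given $Y$ of dimension $k$, choose $Y_0\in\mathcal G_k$ with $\|Q_Y-Q_{Y_0}\|\leq\theta$. There is an orthogonal map $U$ with $UY_0=Y$ and $\|U-\id\|\leq2\theta$. It is obtained by rotating through the principal angles between $Y_0$ and $Y$, whose sines are at most $\theta$ (see \cite{dk}). If $\|A\|\leq1$, then applying $U$ to eight unit arguments changes the value of $A$ by at most $16\theta=\gamma$, and it does not change the value of $E$. Replacing $R:Y^\perp\to Y$ by $U^{-1}RU:Y_0^\perp\to Y_0$, we conclude that
$$\Phi_A(Y_0)\leq\Phi_A(Y)+\gamma.$$

Hence, if $\|A\|\leq1$ and $\Phi_A(Y)\leq\gamma$ for some $Y$ of dimension $k$, then $\Phi_A(Y_0)<3\gamma$ for some $Y_0\in\mathcal G_k$. By Lemma \ref{smallball}, the latter event has probability at most
$$(65/\gamma)^{2q}(3\cdot10^4\gamma)^{3q}=(65^2\cdot27\cdot10^{12}\gamma)^q\leq8^{-q}\leq8^{-(n-1)}.$$
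The sum of these bounds over $k$ is at most $(n-2)8^{-(n-1)}<\frac12$, and the lemma follows.
\end{proof}

\section{Proof of Theorem \ref{main2}}
\label{secmain2}

Fix a form $A$ as in Lemma \ref{form}, and let $X$ be the space defined by $A$ and $\delta$ in Lemma \ref{projection}. Then $d_{BM}(X,\ell_2^n)\leq1+\delta$. Put $\eta=10^{-41}\delta^2$, so that $64\sqrt\eta\leq\delta$. Suppose that $\lambda(Y,X)\leq1+\eta$ for some $Y$ with $2\leq\dim Y\leq n-1$. By Lemma \ref{projection},
$$\Phi_A(Y)\leq128\cdot10^{-41/2}+3\delta<5\cdot10^{-19}+3\cdot10^{-19}<10^{-18}.$$
This contradicts the choice of $A$. \qed

\medskip
The lower bound in Corollary \ref{cor2} is the case $\delta=10^{-19}$.

\section{Concluding remarks}
\label{secend}

Two different constructions were unavoidable, because a hyperplane with projection constant close to $2$ forces a well complemented two-dimensional subspace. (For the extremal value $2-\frac2n$ this phenomenon was observed in \cite{kob14}.) Indeed, suppose that $\lambda(\ker f,X)\geq2-\varepsilon$, where $\|f\|=1$ and $\varepsilon<\frac12$, and take $w$ with $\|w\|=f(w)=1$. There is $y$ with $\|y\|=1$, $f(y)\geq0$ and $\|y-f(y)w\|\geq2-\varepsilon$. Then $f(y)\geq1-\varepsilon$ and $\|y\pm w\|\geq2-2\varepsilon$. So the span $Y$ of $y$ and $w$ is within distance $(1-2\varepsilon)^{-1}$ of $\ell_1^2$, which is isometric to $\ell_\infty^2$. Hence $\lambda(Y,X)\leq(1-2\varepsilon)^{-1}$.

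Corollary \ref{cor1} shows that $2-\Lambda_H(n)$ decays polynomially, but it does not identify the exponent. We have no reason to think that $\frac17$ is optimal.

\begin{problem}
Determine the order of $2-\Lambda_H(n)$. It lies between $1/n$ and $(\log n/n)^{1/7}$, up to absolute constants.
\end{problem}

Corollary \ref{cor2} determines the order of $\Lambda(n)-1$, but not its asymptotic value. Our constants were not optimized, and for $n=3$ the bound of \cite{epp} is far better. In the other direction, Dvoretzky's theorem together with the value $4/\pi$ of the absolute projection constant of $\ell_2^2$ (see \cite{gru}) gives $\limsup_n\Lambda(n)\leq4/\pi$.

\begin{problem}
Does $\Lambda(n)$ converge as $n\to\infty$? If so, what is the limit?
\end{problem}

\end{document}
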